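\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem*{main}{Main Theorem}
\newtheorem*{thmA}{Theorem 1.6}
\newtheorem*{thmB}{Theorem 2.1}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem*{conv}{Notation and Convention}
\newcommand{\cO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fp}{\mathfrak p}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\begin{document}
\title{Gorenstein terminal fourfold flips in arbitrary characteristic}
\author{Claude}
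\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the flip of every flipping contraction from a Gorenstein terminal $4$-fold over an algebraically closed field of any characteristic, including $2$, $3$ and $5$. Neither resolution of singularities in dimension $4$ nor $F$-purity is assumed, and the $4$-fold may have arbitrary normal singularities of index one at finitely many points. The canonical algebra is generated in degree one, and the flip exists in families over any Noetherian base.
\end{abstract}
\maketitle

\section{Introduction}

The Minimal Model Program depends on the existence of flips. We begin by fixing the terms.

\begin{defn}
A \emph{flipping contraction} is a projective birational morphism $f\colon X\to Y$ of normal varieties such that $\Exc f$ is nonempty of codimension at least $2$ and $-K_X$ is $f$-ample. We put no condition on the Picard number. Its \emph{flip} is a small projective birational morphism $f^+\colon X^+\to Y$ with $X^+$ normal and $K_{X^+}$ $f^+$-ample.
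\end{defn}

The flip exists if and only if $\bigoplus_{m\ge0}\cO_Y(mK_Y)$ is finitely generated. For complex $4$-folds, Kawamata \cite{Kaw} treated the smooth case, and Kachi \cite{Kac} treated isolated complete intersection singularities under an extra hypothesis. Takagi then proved the following.

\begin{thm}[{\cite[Corollaries 2.2 and 2.3]{T}}]
An extremal flipping contraction $f$ from a complex Gorenstein terminal $4$-fold has a flip. Moreover $X^+$ is Gorenstein terminal, $\dim\Exc f=2$ and $\dim\Exc f^+=1$.
\end{thm}

In characteristic $0$, klt flips are now known to exist, by Shokurov \cite{Sh} in dimension $4$ and by Birkar, Cascini, Hacon and McKernan \cite{BCHM} in general. In characteristic $p>0$, $3$-fold flips were constructed for $p>5$ in \cite{HX}, \cite{Bi} and for $p=5$ in \cite{HW1}. In dimension $4$ the closest work is that of Hacon and Witaszek \cite{HW2}. They assume $p>5$ and treat two relative situations, birational morphisms to $\mathbb Q$-factorial $4$-folds and semistable families, in part assuming the existence of log resolutions.

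We extend Takagi's theorem to all characteristics, with no conjectural input, and we weaken its hypothesis on the singularities. Our object is the following.

\medskip
$(*)$ $f\colon X\to Y$ is a flipping contraction of $4$-folds over an algebraically closed field $k$, the divisor $K_X$ is Cartier, and $X$ is Gorenstein terminal outside a finite set $\Xi$ of closed points.
\medskip

At the points of $\Xi$ we do not assume that $X$ is Cohen--Macaulay or log canonical.

Takagi starts from the freeness of $|-K_X|$ and concludes with the extension theorem of Siu, Kawamata and Nakayama. Both rest on vanishing theorems which fail in characteristic $p$. We replace them by the two results below, in which $p>0$ and $P\in f(\Exc f)$ is a closed point.

\begin{thmA}
After extending the ground field and completing $Y$ at $P$, there is an effective Cartier divisor $C\equiv-K_X$ with only Gorenstein terminal singularities.
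\end{thmA}

\begin{thmB}
For every $j\ge0$, every section of $\cO_C(-jC)$ extends to the $4$-fold.
\end{thmB}

\begin{main}[See Corollary \ref{cor:main}]
Let $f$ be as in $(*)$, with $k$ of any characteristic.
\begin{enumerate}
\item The algebra $\bigoplus_{m\ge0}\cO_Y(mK_Y)$ is generated in degree one. In particular the flip of $f$ exists, and it is the blow-up of $\omega_Y$.
\item $\Exc f$ is purely $2$-dimensional and has finite image in $Y$. The locus $\Exc f^+$ is a curve, along which $X^+$ is Gorenstein. If $X$ is Gorenstein terminal, so is $X^+$.
\item $Y$ is Cohen--Macaulay along $f(\Exc f)$, the divisor $-K_X$ is $f$-free, and $R^1f_*\cO_X(mK_X)=0$ for all $m\ge0$.
\end{enumerate}
\end{main}

It follows that Gorenstein terminal $4$-fold flips exist in families over any Noetherian base, possibly nonreduced or of mixed characteristic, and commute with base change (Corollary \ref{cor:fam}). The varieties $X$ and $Y$ need not be $F$-pure (Example \ref{ex:1}). The finite set $\Xi$ cannot be replaced by a curve (Example \ref{ex:2}). Our proof uses that $K_X$ is Cartier and that $X$ is terminal outside $\Xi$, so it does not give general klt $4$-fold flips in characteristic $p$.

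The divisor $C$ is built formally along the fiber, so that only cohomology of curves is needed. Theorem 2.1 starts from the lifting of sections by the Frobenius trace, as in \cite{Sc2} and \cite{HX}. Without $F$-regularity this does not produce all sections. We first get them asymptotically, by a maximum principle on a space of semivaluations which is similar in spirit to the extremal argument of Popa and Schnell \cite{PS}. A formal argument of Grothendieck--Lefschetz type then gives exact surjectivity.

\begin{conv}
\begin{enumerate}
\item Gorenstein includes Cohen--Macaulay. Terminal means that every exceptional divisor on every normal birational model has positive discrepancy. A terminal scheme is regular in codimension $2$ \cite[Theorem 2.29]{Ko2}.
\item We put $L=\omega_X^{-1}$ and use the same letter for its pull-backs. Over a local ring, nef and $\equiv$ refer to curves in the closed fiber.
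\item In characteristic $p$ we write $q=p^e$. The Frobenius morphism is $F$, and $\Tr^e\colon F^e_*\omega\to\omega$ is its trace. If $\cO$ is an $F$-finite regular local ring and $0\ne c\in\cO$, then $\Tr^e(F^e_*(c\omega))=\omega$ for $e\gg0$.
\end{enumerate}
\end{conv}

\section{Preliminaries}

\begin{thm}\label{thm:quoted}
\begin{enumerate}
\item Let $M$ be an ample line bundle on a scheme projective over a Noetherian ring. There is $n_0$ such that $H^i(M^n\otimes N)=0$ for all $i>0$, $n\ge n_0$ and all nef line bundles $N$.
\item A normal integral scheme of dimension at most $3$, separated and of finite type over an excellent ring, has a proper resolution which is an isomorphism over the regular locus. It also has a projective resolution.
\item A Gorenstein local ring of dimension $d$, multiplicity $\mu$ and embedding dimension $\mu+d-2$ has a Gorenstein associated graded ring.
\item Let $S$ be a ring of characteristic $p$ and $h\in S$ a nonzerodivisor which is not a unit. For $a\in S[1/h]$ put
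\[
v(a)=\lim_{n\to\infty}\tfrac1n\sup\{\,l\in\mathbb Z\mid a^n\in h^lS\,\}.
\]
Let $\mathcal W$ be the set of semivaluations $w\colon S[1/h]\to\mathbb R\cup\{\infty\}$ with $w\ge0$ on $S$ and $w(h)=1$. Then $v(a)=\min_{w\in\mathcal W}w(a)$.
\end{enumerate}
\end{thm}

\begin{proof}
See \cite[Theorem 1.5]{Ke} for (1), \cite[Theorem 1.1]{CP} and \cite[Corollary 3]{KW} for (2), and \cite{Sa} for (3). Part (4) is the spectral radius formula \cite[Theorem 1.3.1]{Be} for the completion of $S[1/h]$ along the filtration $h^lS$. A semivaluation satisfies the axioms of a valuation, except that nonzero elements may have value $\infty$.
\end{proof}

The next lemma is well known; cf.\ \cite[\S3.4]{V}.

\begin{lem}\label{lem:curves}
Let $Z$ be projective over a complete Noetherian local ring containing a field. Assume that the closed fiber has dimension at most $1$ and that $H^1(\cO_Z)=0$. Let $N,N'$ be nef line bundles. Then $N$ is globally generated, $H^1(N)=0$, and $H^0(N)\otimes H^0(N')\to H^0(N\otimes N')$ is surjective. If $N\equiv0$, then $N$ is trivial.
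\end{lem}

\begin{proof}
By flat base change we may assume that the residue field is algebraically closed. Since $H^2$ of every coherent sheaf vanishes, $H^1(\cO)=0$ on every thickening of the closed fiber. Hence a line bundle on $Z$ is determined by its degrees on the curves of that fiber. As the base is Henselian, a general point of such a curve is cut out on the reduced fiber by an effective Cartier divisor of $Z$. So $N$ is represented by two disjoint effective divisors. Thus it is globally generated and $H^1(N)=0$.

The kernel $\mathcal K$ of the map $\cO_Z^n\to N$ given by generators of $H^0(N)$ has $H^1(\mathcal K)=0$. Hence $H^1(\mathcal K\otimes N')=0$, which gives the surjectivity.
\end{proof}

The following goes back to Reid \cite{R}; see Tanaka \cite{Tan} for Gorenstein terminal $3$-folds in characteristic $p$. We give a proof because our residue fields are imperfect.

\begin{prop}\label{prop:double}
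Let $(\cO,\m)$ be a complete normal Gorenstein terminal local ring of dimension $3$ with infinite residue field. Then its multiplicity $\mu$ is at most $2$.
\end{prop}

\begin{proof}
Let $J=(x,y,z)$ be a minimal reduction of $\m$, so that $\cO/J$ is Gorenstein of length $\mu$. Let $Z_0$ be the blow-up of $\m$, $Z$ its normalization, and $\Delta_0,\Delta$ their closed fibers.

We first show $\m^3\subset J$. Consider the exact sequence
\[
H^2(Z,\cO_Z)\to H^3_\m(\cO)\to H^3_\Delta(Z,\cO_Z).
\]
The second map is dual to $H^0(\omega_Z)\to\omega_\cO$, which is surjective since the discrepancies are nonnegative. So the first map is zero. For $a\in\m^3$, the fraction $a/xyz$ is a \v Cech cocycle of $\cO_Z$ for the three standard charts. Its class in $H^3_\m(\cO)$ therefore vanishes, which means $a\in J$.

Suppose $\mu\ge3$. Then $\cO/J$ has Hilbert function $(1,\mu-2,1)$, and $\cO$ has embedding dimension $\mu+1$. By Theorem \ref{thm:quoted}(3) the associated graded ring is Gorenstein, and its Artinian reduction has socle in degree $2$. Hence $Z_0$ is Gorenstein and $\omega_{\Delta_0}\simeq\cO_{\Delta_0}(-1)\simeq\cO_{\Delta_0}(\Delta_0)$. By adjunction, the exceptional Cartier divisor $K_{Z_0/\cO}$ is numerically trivial. Its pull-back to $Z$ is zero by the negativity lemma. So $K_{Z/\cO}\le0$, a contradiction.
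\end{proof}

From here to the end of the proof of Theorem \ref{thm:ext}, we consider the object $(*)$ with $\operatorname{char}k=p>0$ and $Y$ affine. We fix a closed point $P\in f(\Exc f)$ and put $E=f^{-1}(P)_{\rm red}$. By a \emph{surface} we mean a $2$-dimensional component $W$ of $E$. We denote its generic point by $\eta_W$ and its normalization by $\pi\colon\overline W\to W$. Note that $X$ is regular at $\eta_W$.

\begin{lem}\label{lem:filt}
There are ideals $J_0\supset J_1\supset\cdots$ of $\cO_X$, with quotients $Q_\nu=J_\nu/J_{\nu+1}$, which satisfy the following.
\begin{enumerate}
\item $J_0$ is the unit ideal at every $\eta_W$. For each $m$ we have $0\neq J_\nu\subset I_E^m$ if $\nu\gg0$.
\item If $Q_\nu$ is nonzero at $\eta_W$, then $I_WQ_\nu=0$ and there is a map
\[
(\pi_*F^e_*L^b)^{\oplus r}\to Q_\nu\otimes L^{-1}
\]
which is surjective at $\eta_W$. Here $e\ge1$, $b\ge0$, and $H^i(\overline W,L^n)=0$ for all $i>0$ and $n\ge b$.
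\end{enumerate}
\end{lem}

\begin{proof}
Let $\fb$ be the image of $H^0(\omega_X)\otimes L\to\cO_X$. Its zero set is $\Exc f$, and $\fb^n$ is a quotient of a direct sum of copies of $L^n$. Choose ideals $\cO_X=\fa_0\supset\dots\supset\fa_l=\fb$ such that each $N_i=\fa_i/\fa_{i+1}$ is killed by the ideal of one irreducible component of $\Exc f$. Fix $a\gg0$ such that, whenever this component is a surface $W$, there is a generically surjective map from a direct sum of copies of $\pi_*L^{-a}$ to $N_i$.

Choose $n_0\gg a$, and then $e\ge1$ such that $\Tr^e(F^e_*(\fb^{n_0}\omega_X))=\omega_X$ at every $\eta_W$. Define ideals $J_{n,i}$ by
\[
J_{n,i}\,\omega_X=\Tr^e\bigl(F^e_*(\fb^n\fa_i\,\omega_X)\bigr)\qquad(n\ge n_0,\ 0\le i<l),
\]
and order them lexicographically. For each $m$ we have $\fb^n\subset(I_E^m)^{[q]}$ if $n\gg0$, which gives (1). The quotient at the place $(n,i)$, tensored with $\omega_X=L^{-1}$, is a quotient of a direct sum of copies of $F^e_*(N_i\otimes L^{n-1})$. This gives (2) with $b=n-1-a$, by Serre vanishing.
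\end{proof}

Let $H_\nu\supset J_\nu$ be the ideal of functions whose germ at each $\eta_W$ lies in $J_\nu$, and let $Z_\nu$ be the subscheme it defines. Then $Z_0=\emptyset$, and $Z_\nu$ is supported on a union of surfaces. For each surface $W$ there is a unique $\nu$ with $W\not\subset Z_\nu$ and $W\subset Z_{\nu+1}$. We say that $W$ \emph{enters} at $\nu$. In this case $H_{\nu+1}=H_\nu\cap I_W$, because $I_WQ_\nu=0$.

\begin{thm}[Shape of the exceptional locus]\label{thm:shape}
Let $W$ be a surface which enters at $\nu$.
\begin{enumerate}
\item $W$ is normal outside a finite set, and $L$ is globally generated on $\overline W$.
\item Outside a finite set, the scheme $Z_\nu\cap W$ is empty or is an integral rational curve of $L$-degree $1$.
\item If $Q_\mu$ is nonzero at $\eta_W$, then $H^1(\Gamma,Q_\mu\otimes L|_\Gamma)=0$ for a general member $\Gamma$ of $|L|$ on $\overline W$.
\end{enumerate}
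\end{thm}

\begin{proof}
The nonzero ideal $J_\nu\cO_W$ is a quotient of $Q_\nu$. So Lemma \ref{lem:filt} gives a nonzero map $\pi_*F^e_*L^b\to L^{-1}|_W$ whose image is $\mathcal I\otimes L^{-1}$ with $\mathcal I\subset J_\nu\cO_W$. As the target is torsion free, this map is $\cO_{\overline W}$-linear. Thus $\mathcal I$ is an ideal of both $\cO_W$ and $\cO_{\overline W}$. Let $B$ be the divisorial part of its zero scheme on $\overline W$. By duality for $F^e$, the divisor $(1-q)K_{\overline W}-(q+b)L-qB$ is linearly equivalent to an effective one. Hence
\begin{equation}\tag{1.5.1}
(K_{\overline W}+L+B)\cdot L<0.
\end{equation}

On the minimal resolution $\widetilde W$ of $\overline W$, the divisor $K_{\widetilde W}+L$ is therefore negative on some $K$-negative extremal ray. A $(-1)$-curve has positive $L$-degree by minimality, so it does not span this ray. There remain two cases. Either $\widetilde W=\PP^2$ and $\deg L\le2$, or $\widetilde W$ is a $\PP^1$-bundle over a curve of genus $g$ and $L$ has degree $1$ on the fibers. In the latter case $2g-2=(K+L)\cdot L<0$, so $g=0$. In both cases $\widetilde W$ is toric, so the nef bundle $L$ is globally generated, and $(K+L)\cdot L=-2$.

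Now (1.5.1) gives $B\cdot L\le1$. So $B=0$, or $B$ is a rational curve of degree $1$. In the second case $B\to\pi(B)$ is birational, since $L$ comes from $W$. Thus $\cO_W/\mathcal I=\cO_{\overline W}/\mathcal I$ outside a finite set, and so $\cO_W=\cO_{\overline W}$ there. This proves (1). Since $\mathcal I\subset H_\nu\cO_W$, we also get (2).

For (3), note that $\Gamma$ lies in the normal locus of $W$. The sheaf $Q_\mu\otimes L|_\Gamma$ receives a generically surjective map from a direct sum of copies of $F^e_*(L^{b+2q}|_{q\Gamma})$. The latter has no $H^1$, because $H^1(\overline W,L^{b+2q})=H^2(\overline W,L^{b+q})=0$.
\end{proof}

\begin{thm}\label{thm:elephant}
There is a finitely generated field extension $k'/k$ with the following property. Let $(A,\m)$ be the complete local ring of $Y_{k'}$ at $P$, and put $X_A=X\times_Y\Spec A$. Then there is an effective Cartier divisor $C\equiv-K_{X_A}$ on $X_A$ such that
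\begin{enumerate}
\item the closed fiber $\Gamma=C\cap E_{k'}$ has dimension at most $1$, and it has an isolated point on every $1$-dimensional component of $E_{k'}$;
\item $C\to X$ is flat;
\item $C$ is normal, Gorenstein and terminal, with isolated singularities.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Step 1: a divisor on $E$.}
Let $E'$ be the union of the surfaces. Choose a finite set $\Xi'\subset E$ which contains $\Xi\cap E$, the finite sets of Theorem \ref{thm:shape}(1) and (2), and the singular points of $E$ on its $1$-dimensional components. Put $V=H^0(E'\setminus\Xi',L)\subset\bigoplus_WH^0(\overline W,L)$.

The map $V\to H^0(\overline W,L)$ is surjective for each $W$. To see this, add the surfaces in the order in which they enter. Outside $\Xi'$, a new surface is disjoint from the earlier ones or is glued to them along one reduced curve $\ell$ of degree $1$. For every surface $W$ containing $\ell$, the restriction $H^0(\overline W,L)\to H^0(\PP^1,\cO(1))$ to the normalization of $\ell$ is surjective, since $L$ is globally generated on $\overline W$. So any section on either side can be matched on the other side, and the assertion follows by induction.

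Let $\Sigma$ run over the $1$-dimensional components of $E$, and let $k'$ be the function field of $\PP(V)\times\prod_\Sigma\Sigma^{L\cdot\Sigma}$. (The first factor is omitted if $E'=\emptyset$.) Let $\Gamma\subset E_{k'}$ be the sum of the generic member of $|V|$ and the $L\cdot\Sigma$ tautological points on each $\Sigma_{k'}$. It is an effective Cartier divisor which avoids $\Xi'$, and $\Gamma\equiv L$. Since $|V|$ is free on $E'\setminus\Xi'$, we have:
\begin{enumerate}
\item[(a)] the fibers of $\Gamma\to E$ are localizations of smooth schemes;
\item[(b)] $\Gamma$ contains no nonempty closed subvariety of $E_{k'}$ defined over $k$.
\end{enumerate}
By (b), $\Gamma$ contains no associated point of a coherent sheaf which is supported on $E$ and defined over $k$.

\emph{Step 2: formal extension.}
At the isolated points of $\Gamma$ we lift a local equation arbitrarily. In the rest of this step we delete the curves $\Sigma$ from $X$, and we omit the subscript $k'$.

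Let $m(\nu)$ be the largest $m\ge0$ with $J_\nu\subset I_E^m$. The ideals $H_\nu\cap I_E^{m(\nu)}$ are cofinal with the powers of $I_E$. We construct compatible effective Cartier divisors on the corresponding subschemes, each restricting to $\Gamma$ on the surfaces which have entered. We pass through the two inclusions
\[
H_\nu\cap I_E^{m(\nu)}\ \supset\ H_{\nu+1}\cap I_E^{m(\nu)}\ \supset\ H_{\nu+1}\cap I_E^{m(\nu+1)}.
\]

Consider the first inclusion. If a surface $W$ enters at $\nu$, then $m(\nu)=0$ and we must pass from $Z_\nu$ to $Z_\nu\cup W$. Near $\Gamma$ the scheme $Z_\nu\cap W$ is reduced. So the divisor already constructed and $\Gamma|_W$ agree on it, and they glue.

If no surface enters, the quotient $\mathcal J$ of the first inclusion is zero unless $Q_\nu$ is nonzero at some $\eta_W$. In that case $W\subset Z_\nu$ and $I_W\mathcal J=0$, so $\mathcal J$ is a square zero ideal. The local extensions of our divisor form a torsor under $\mathcal J\otimes L|_{\Gamma\cap W}$. The natural map $Q_\nu\to\mathcal J$ is an isomorphism at $\eta_W$, hence surjective at the generic points of $\Gamma\cap W$ by (b). By semicontinuity, Theorem \ref{thm:shape}(3) applies to the generic member $\Gamma\cap W$. So $H^1(\mathcal J\otimes L|_{\Gamma\cap W})=0$, and the divisor extends.

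The second inclusion is an equality at every $\eta_W$. It is a composite of square zero extensions defined over $k$, whose ideals have support of dimension at most $1$. These supports meet $\Gamma$ in finite sets by (b), so there is no obstruction.

Grothendieck's existence theorem now gives an effective Cartier divisor $C\subset X_A$ with $C\cap E_{k'}=\Gamma$.

\emph{Step 3: singularities.}
Let $x$ be a closed point of $C$ and $\xi\in E$ its image. By (b), $\xi$ is not a closed point. So $\cO_{X,\xi}$ is Gorenstein terminal of dimension at most $3$. The map $\cO_{X,\xi}\to\cO_{X_A,x}$ is flat, and its closed fiber is a localization of the domain $k(\xi)\otimes_kk'$. The equation of $C$ is nonzero in this fiber. Hence $\cO_{X,\xi}\to\cO_{C,x}$ is flat, and by (a) its closed fiber is geometrically regular. In particular $C$ is Gorenstein.

Take a resolution of $\Spec\cO_{X,\xi}$ which is an isomorphism outside $\xi$. Its base change to $\cO_{C,x}$ is regular at the points over $x$, being flat with regular fiber over a regular scheme. So it is a resolution of $\Spec\cO_{C,x}$. The relative canonical divisor commutes with this base change, so it contains every exceptional divisor. The singular locus lies over $\xi$, and it is empty unless $\dim\cO_{X,\xi}=3$. By flatness it has codimension $3$. This proves (3).
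\end{proof}

We put $M=\cO_{X_A}(C)$, which is ample, and
\[
R=\bigoplus_{j\in\mathbb Z}R_j,\quad R_j=H^0(C,M^{-j}),\qquad G=\bigoplus_{j\ge0}R_j,\qquad D=\Spec R_0.
\]
We do not yet know that $C$ is connected. The construction of the flop below by an involution is that of \cite{Ko1}.

\begin{prop}\label{prop:flop}
\begin{enumerate}
\item $C\to D$ is an isomorphism outside the closed points of $D$. Moreover $H^1(\cO_C)=0$ and $\omega_C\simeq\cO_C$.
\item $G$ is generated by $R_1$ over $R_0$. Put $C^+=\Proj G$ and $N=\cO_{C^+}(1)$. Then $(C^+,N)$ is abstractly isomorphic to $(C,M|_C)$, and it coincides with $(C,M^{-1}|_C)$ outside the closed points of $D$. For $j\ge0$ we have $H^0(N^j)=R_j$ and $H^1(N^j)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
We may treat each connected component of $C$ separately. By flatness, the preimage of $\Exc f$ has codimension at least $2$ in $C$. So $C\to D$ is a small birational morphism of $3$-dimensional schemes, which gives the first assertion.

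By adjunction $\omega_C\equiv0$. By Theorem \ref{thm:quoted}(1) there is $n$ with $H^1(\omega_C^{1-q}\otimes M^n)=0$ for all $q$. Take $0\ne\beta\in R_n$. For $e\gg0$ the composite
\[
F^e_*(\omega_C^{1-q}\otimes M^n)\xrightarrow{\ \beta\ }F^e_*\omega_C^{1-q}\xrightarrow{\Tr^e}\cO_C
\]
is surjective at the generic points of the curves in $\Gamma$, where $C$ is regular. The support of its cokernel is thus finite over $D$. Since $H^2$ vanishes on $C$, we get $H^1(\cO_C)=0$. Lemma \ref{lem:curves} then gives $\omega_C\simeq\cO_C$.

By Grothendieck duality $D$ is Gorenstein. It is terminal because $C\to D$ is small. By Proposition \ref{prop:double}, $R_0$ is regular or is free of rank $2$ over a power series ring $\Lambda$. In the first case let $\sigma$ be the identity. In the second case let $\sigma$ be the automorphism $a\mapsto\operatorname{tr}_{R_0/\Lambda}(a)-a$, which is the identity if the extension is inseparable. For every Weil divisor $B$ on $D$, the divisor $B+\sigma B$ is principal; in the second case it is the pull-back of the push-forward of $B$ to $\Spec\Lambda$. Hence $\sigma$ extends to a graded isomorphism $G\simeq\bigoplus_{j\ge0}H^0(C,M^j)$. Now (2) follows from Lemma \ref{lem:curves}.
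\end{proof}

\section{Proof of the main theorem}

Put $I_j=H^0(X_A,\cO(-jC))\subset A$ for $j\ge0$. Let $S_j\subset R_j$ be the image of $H^0(X_A,M^{-j})$ for $j\in\mathbb Z$, and let $S=\bigoplus S_j$. Thus $S_j=I_j/I_{j+1}$ for $j\ge0$.

\begin{thm}\label{thm:ext}
$C$ is connected. For all $j\ge0$ we have $S_j=R_j$ and $I_j=I_1^j$.
\end{thm}

\begin{proof}
Let $\Omega\subset\Spec A$ be the preimage of $f(\Exc f)$. If $a\in A$ vanishes on $\Omega$, then $X_A$ is affine over $\{a\ne0\}$, so
\begin{equation}\tag{2.1.1}
S[1/a]=R[1/a].
\end{equation}
The preimage of $\Omega$ has codimension at least $2$ in $C$. Let $\widetilde C$ be a projective resolution of its normalized blow-up. Since $C$ is terminal, $K_{\widetilde C/C}$ is effective and its support contains the preimage of $\Omega$. Write $\widetilde C\to D$ as the blow-up of an ideal $\fa=(a_0,\dots,a_r)\subset R_0$, with $r\ge1$.

The ring $R_0$ is finite over $A$. So by prime avoidance there is $h\in\m$ which vanishes on $\Omega$ and whose image in $R_0$ is a nonzerodivisor lying in $\fa$.

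As $\omega_C\simeq\cO_C$, the $F_*\cO_C$-module $\mathcal Hom(F_*\cO_C,\cO_C)$ has a generator $\Phi$. Then $\Phi^e$ generates $\mathcal Hom(F^e_*\cO_C,\cO_C)$. Twisting gives maps $\Phi^e\colon R_{qj}\to R_j$ with $\Phi^e(x^qy)=x\Phi^e(y)$. They extend to fractions.

\begin{claim}\label{cl:trace}
There is $c\ge0$ such that $\Phi^e(h^cS_{qj})\subset S_j$ for all $e\ge1$ and $j\in\mathbb Z$.
\end{claim}

\begin{proof}
The line bundle $\mathcal P=\omega_{X_A}(C)$ is numerically trivial. The trace gives a map $F^e_*\mathcal P^{1-q}\to\cO_{X_A}$. By adjunction along the Gorenstein Cartier divisor $C$ (see \cite{Sc1}), it induces the trace map $F^e_*\omega_C^{1-q}\to\cO_C$. The latter is $\Phi^e$ for a suitable trivialization of $\omega_C^{1-q}$.

By Theorem \ref{thm:quoted}(1) there is $n$, independent of $e$, with $H^1(\mathcal P^{1-q}\otimes M^{n-1})=0$. So $H^0(X_A,\mathcal P^{1-q}\otimes M^n)\to R_{-n}$ is surjective. It follows that
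\[
\Phi^e(R_{-n}S_{qj+n})\subset S_j.
\]
By (2.1.1), and since $C$ is affine over $\{h\ne0\}$, the ideal $R_{-n}S_n\subset R_0$ contains a power $h^c$.
\end{proof}

Define $v$ and $\mathcal W$ on $S[1/h]=R[1/h]$ as in Theorem \ref{thm:quoted}(4). Every $w\in\mathcal W$ is nonnegative on $R_0$, which is finite over $S_0$. Since $h\in\fa$, we have $0\le\min_iw(a_i)\le1$.

\begin{claim}\label{cl:max}
$v(g)\ge0$ for every homogeneous $g\in R$.
\end{claim}

\begin{proof}
Suppose $v(g)<0$, and take $n$ with $nv(g)+r<0$. Let $\Theta$ be the finite set of products of $g^n$ with the monomials of degree $r$ in $a_0,\dots,a_r$. Put $\lambda=\min_{\theta\in\Theta}v(\theta)$. Using a semivaluation which computes $v(g)$, we see that $\lambda<0$.

Now choose $w\in\mathcal W$ with $\min_{\theta\in\Theta}w(\theta)=\lambda$. We may assume $w(a_0)=\min_iw(a_i)$. Then $\lambda=w(g^na_0^r)$, so $w(g)<0$. The semivaluation $w$ is nonnegative on the chart $R_0[a_1/a_0,\dots,a_r/a_0]$ of $\widetilde C$. The elements of positive value define a point $z\in\widetilde C$, and $w$ extends to $\cO_z=\cO_{\widetilde C,z}$.

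The point $z$ lies over $\Omega$. Indeed, otherwise some $a\in A$ vanishing on $\Omega$ has $w(a)=0$, and (2.1.1) gives $w(g)\ge0$. So a local equation $\kappa$ of $K_{\widetilde C/C}$ vanishes at $z$. It also divides a power of $h$. Therefore
\begin{equation}\tag{2.3.1}
0<w(\kappa)<\infty.
\end{equation}
The map $\widetilde\Phi^e(x)=\kappa\,\Phi^e(x/\kappa)$ generates $\operatorname{Hom}(F^e_*\cO_z,\cO_z)$.

Fix a rational number $\lambda'<\lambda$. There is $d>0$ with $d\lambda'\in\mathbb Z$ and $\theta^d\in h^{d\lambda'}S$ for all $\theta\in\Theta$. Also a fixed power of $h$ multiplies $R_0$ into $S_0$. Hence there is $c'$, independent of $q$, such that
\[
h^{l}R_0\,\theta_1\cdots\theta_q\subset h^cS\quad\text{for all }\theta_i\in\Theta,\qquad\text{where } l=c'-\lfloor\lambda'q\rfloor.
\]
Write $l=qu+s$ with $0\le s<q$. The $\cO_z$-module $F^e_*\cO_z$ is generated by the elements
\[
b=b_0\prod_{i=1}^r(a_i/a_0)^{\alpha_i}\qquad(b_0\in R_0,\ 0\le\alpha_i<q).
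\]
For such $b$, the element $(g^na_0^r)^qb$ is $b_0$ times a product of $q$ members of $\Theta$. So Claim \ref{cl:trace} gives
\begin{equation}\tag{2.3.2}
h^ug^na_0^r\,\kappa^{-1}\widetilde\Phi^e(\kappa h^sb)=\Phi^e\bigl(h^l(g^na_0^r)^qb\bigr)\in S.
\end{equation}

Let $\mathfrak j\subset\cO_z$ be the ideal generated by all the $\widetilde\Phi^e(\kappa h^sb)$. It contains the image of $\kappa h^s$ under every $\cO_z$-linear map $F^e_*\cO_z\to\cO_z$. As $\cO_z$ is regular, $F^e_*\cO_z$ is free, and so $\kappa h^s\in\mathfrak j^{[q]}$. Thus some $b$ satisfies $w(\widetilde\Phi^e(\kappa h^sb))\le(w(\kappa)+s)/q$. Applying $w$ to (2.3.2) for this $b$, we get
\[
0\le\frac lq+\lambda-\Bigl(1-\frac1q\Bigr)w(\kappa).
\]
Letting $q\to\infty$ gives $w(\kappa)\le\lambda-\lambda'$. Letting $\lambda'\to\lambda$ now contradicts (2.3.1).
\end{proof}

Since $C$ and $C^+$ are isomorphic in codimension $1$, $\Phi$ also generates $\mathcal Hom(F_*\cO_{C^+},\cO_{C^+})$. Let $\tau\subset\cO_{C^+}$ be the test ideal. It is the smallest ideal sheaf which is nonzero on every component and satisfies $\Phi(\tau)\subset\tau$ (see \cite{Sc1}). By minimality $\Phi(\tau)=\tau$. The ideal $\tau$ is trivial on the regular locus, so its zero set consists of finitely many closed points.

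\begin{claim}\label{cl:tau}
There is $j_0\ge1$ such that $H^0(C^+,\tau\otimes N^j)\subset S_j$ for all $j\ge j_0$. Moreover there is $\beta$ such that $\dim_{k'}R_j/S_j\le\beta$ for all $j\ge0$, and $\Omega=\{\m\}$.
\end{claim}

\begin{proof}
We have $\Phi^{e+1}(h\tau)\supset\Phi^{e+1}(h^p\tau)=\Phi^e(h\tau)$. The stable value of this increasing sequence is preserved by $\Phi$, so it is $\tau$. Choose $e_0$ such that $\Psi=\Phi^{e_0}(h\,\cdot\,)\colon F^{e_0}_*\tau\to\tau$ is surjective. By Serre vanishing for the kernels, there is $j_0$ such that $\Psi$ and $\Phi\colon F_*\tau\to\tau$ are surjective on global sections after twisting by $N^j$, for all $j\ge j_0$.

Fix $j\ge j_0$. Since $\Psi\circ\Phi^e=\Phi^{e+e_0}(h^{p^e}\,\cdot\,)$, for every $e$ we have
\[
H^0(\tau\otimes N^j)\subset\Phi^{e+e_0}\bigl(h^{p^e}R_{p^{e+e_0}j}\bigr).
\]
Apply Claim \ref{cl:max} to finitely many generators of $G$. It shows that for each $\varepsilon>0$ there is $c_\varepsilon$ with $h^{\lceil\varepsilon i\rceil+c_\varepsilon}R_i\subset S_i$ for all $i\ge0$. Taking $\varepsilon=1/(2p^{e_0}j)$, we get $h^{p^e}R_{p^{e+e_0}j}\subset h^cS$ for $e\gg0$. Claim \ref{cl:trace} now gives the first assertion.

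Suppose that the fiber of $X_A$ over a nonclosed point of $\Spec A$ contains a curve. The ample divisor $C$ meets it at some point $x$. For $j>0$ all sections of $M^{-j}$ vanish on the curve, so all elements of $S_j$ vanish at $x$. But near $x$ we have $C=C^+$ and $\tau$ is trivial, and $\tau\otimes N^j$ is globally generated for $j\gg0$. This contradicts the first assertion. Hence $\Omega=\{\m\}$.

By (2.1.1), each $R_j/S_j$ now has finite length. For $j\ge j_0$ its dimension over $k'$ is at most that of $\cO_{C^+}/\tau$.
\end{proof}

\begin{claim}\label{cl:ring}
There are a Noetherian ring $A'\supset A$ and an ideal $I'\subset A'$ with the following properties. The ring $A'$ is $I'$-adically complete, $\operatorname{gr}_{I'}A'=G$, and $I_j\subset I'^j$. The induced maps $I_j/I_{j+1}\to I'^j/I'^{j+1}$ are the inclusions $S_j\subset R_j$.
\end{claim}

\begin{proof}
The ideal $\fc=\bigoplus_{j\ge j_0}H^0(\tau\otimes N^j)$ of $G$ is contained in $S_{\ge0}$. So $S_{\ge0}[1/\gamma]=G[1/\gamma]$ for every homogeneous $\gamma\in\fc$. The open sets $D_+(\gamma)$ cover $U=C^+\setminus V(\tau)$. Since $C^+$ has depth $3$ at its closed points, Proposition \ref{prop:flop} gives
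\begin{equation}\tag{2.5.1}
H^0(U,N^j)=R_j,\qquad H^1(U,N^j)=0\qquad(j\ge0).
\end{equation}

Consider the extended Rees algebra $\mathcal R=\bigoplus_{j\in\mathbb Z}I_jt^j$, where $I_j=A$ for $j\le0$. The element $u=t^{-1}$ is a nonzerodivisor and $\mathcal R/u\mathcal R=S_{\ge0}$. For $0\le j\le n$ define a sheaf $\mathcal F^j_n$ on $U$ by
\[
\mathcal F^j_n(D_+(\gamma))=\bigl((u^j\mathcal R/u^n\mathcal R)[1/\tilde\gamma]\bigr)_0,
\]
where $\tilde\gamma\in\mathcal R$ is a homogeneous lift of $\gamma$. The choice of lift does not matter, as $u$ acts nilpotently. Then $\mathcal F^0_n$ is a sheaf of $A$-algebras, filtered multiplicatively by the $\mathcal F^j_n$, and $\mathcal F^j_n/\mathcal F^{j+1}_n=N^j|_U$ for $j<n$.

Put $A'=\varprojlim_nH^0(U,\mathcal F^0_n)$. By (2.5.1) it is a complete filtered ring with associated graded ring $G$. Since $G$ is Noetherian and generated in degree one, $A'$ is Noetherian and its filtration consists of the powers of an ideal $I'$. The natural map $A\to A'$ induces the stated inclusions. It is injective because $\bigcap I_j=0$.
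\end{proof}

It remains to prove $A'=A$. The idempotents of $R_0$ lift to $A'$, and $G$ is a product of $4$-dimensional domains. So $A'$ is a product of complete local domains of dimension $4$, one for each component of $C$. By Claim \ref{cl:tau},
\begin{equation}\tag{2.1.2}
\dim_{k'}A'/(A+I'^j)\le\beta j.
\end{equation}

Suppose that $A'/\m A'$ has positive dimension. Choose a prime $\fp\supset\m A'$ with $\dim A'/\fp=1$, and put $B=A'/\fp^{(n)}$ with $n>\beta$. The ideal $I'B$ is primary to the maximal ideal, because $A'/I'$ is finite over $A$. As $\fp$ is not a minimal prime, $B_\fp$ has length at least $n$. So the multiplicity of $I'B$ is at least $n$, and $\dim_{k'}B/I'^jB\ge nj-O(1)$. On the other hand the image of $A$ in $B$ is a quotient of $A/\m^n$, so it has finite dimension. This contradicts (2.1.2).

Thus $A'/\m A'$ has finite dimension over $k'$. Since $A$ is complete, $A'$ is finite over $A$. Moreover $I'^d\subset\m A'$ for some $d$, so $\dim_{k'}A'/(A+\m^jA')\le\beta dj$. Hence the $A$-module $A'/A$ has dimension at most $1$. Each factor of $A'$ is a torsion free $A$-module, so $A'$ is a domain birational to $A$. As $A$ is normal, $A'=A$.

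In particular $C$ is connected. The maps $S_j\to R_j$ are injective, so $I_j=A\cap I'^j=I'^j$, and $S_j=R_j$. This completes the proof of Theorem \ref{thm:ext}.
\end{proof}

\begin{cor}\label{cor:main}
The Main Theorem holds.
\end{cor}

\begin{proof}
Let $f^+\colon X^+\to Y$ be the blow-up of $\omega_Y$. We first show the following.

\medskip
$(\dagger)$ $\Exc f$ is purely $2$-dimensional with finite image. The fibers of $f^+$ over this image have dimension at most $1$, $X^+$ is Gorenstein along them, and $R^1f^+_*\cO_{X^+}=0$.
\medskip

Assume $p>0$. We may check $(\dagger)$ after the faithfully flat base change $\cO_{Y,P}\to A$. The image of $\Exc f$ is finite by Claim \ref{cl:tau}. Let $X'$ be the blow-up of $I_1\subset A$. It coincides with $X_A$ over the punctured spectrum. By Theorem \ref{thm:ext}, the Cartier divisor defined by $I_1\cO_{X'}$ is $\Proj G=C^+$. Hence $X'$ is Gorenstein and its closed fiber has dimension at most $1$. Since $H^1(N^j)=0$ for $j\ge0$, the theorem on formal functions gives $H^1(\cO_{X'})=0$.

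The bundle $\omega_{X'}(C^+)$ is trivial on $C^+$, hence trivial by Lemma \ref{lem:curves}. It follows that $C\sim-K_{X_A}$ and $I_1\simeq\omega_A$. So $X'=X^+_A$.

If $E$ had a $1$-dimensional component, the connected set $\Gamma$ would be a single point by Theorem \ref{thm:elephant}(1). Then $X'\to\Spec A$ would be finite, hence an isomorphism. So $\omega_A$ would be free, which is impossible as $-K_X$ is $f$-ample. This proves $(\dagger)$ for $p>0$.

In characteristic $0$, spread out $f$, $f^+$, $\Xi$ and a resolution of $X$ over a finitely generated $\mathbb Z$-algebra. After shrinking the base, every geometric closed fiber satisfies $(*)$, and the formation of $X^+$ commutes with passing to fibers. The conditions in $(\dagger)$ are constructible, so they hold on the generic fiber.

Now let the characteristic be arbitrary. By $(\dagger)$, $X^+$ is normal, $f^+$ is small and $\omega_{X^+}=\cO_{X^+}(1)$. So $f^+$ is the flip, and it is not an isomorphism. Lemma \ref{lem:curves} shows that $\bigoplus f^+_*\omega_{X^+}^m=\bigoplus\cO_Y(mK_Y)$ is generated in degree one. Discrepancies do not decrease under a flip \cite[Lemma 3.38]{KM}, so $X^+$ is terminal if $X$ is. This proves (1) and (2).

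For (3), replace $Y$ by the spectrum of its complete local ring at $P$. Put $Y^\circ=Y\setminus P$ and let $E^+$ be the closed fiber of $f^+$. In the exact sequence
\[
H^i(X^+,mK_{X^+})\to H^i(Y^\circ,mK_Y)\to H^{i+1}_{E^+}(X^+,mK_{X^+}),
\]
the last term is dual to $H^{3-i}(X^+,(1-m)K_{X^+})$. By Lemma \ref{lem:curves} and the bound on the fiber dimension, both outer terms vanish for $i=1$, $m\ge0$ and for $i=2$, $m=0$. Taking $m=0$, we see that $Y$ is Cohen--Macaulay. Since $X$ is normal and $f$ is small, $H^1(X,mK_X)$ injects into $H^1(Y^\circ,mK_Y)=0$.

Finally, if $p>0$, the vanishing of $H^1(\cO_{X_A})$ shows that $H^0(X_A,M)\to H^0(C,M)$ is surjective. The bundle $M|_C$ is globally generated by Lemma \ref{lem:curves}, and $M\simeq L$. So $L$ is $f$-free. In characteristic $0$ this follows by spreading out as above.
\end{proof}

\begin{cor}\label{cor:fam}
Let $T$ be a Noetherian scheme and $\varphi\colon\mathcal X\to\mathcal Y$ a projective morphism of flat $T$-schemes of finite type. Assume that on every geometric fiber $\varphi$ is a flipping contraction from, or an isomorphism of, a Gorenstein terminal $4$-fold. Then $\bigoplus_{m\ge0}\varphi_*\omega_{\mathcal X/T}^m$ is flat over $T$, commutes with every base change, and is generated in degree one over $\cO_{\mathcal Y}$. Its $\Proj$ is a flat family whose fibers are the flips.
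\end{cor}

\begin{proof}
Localize at a point $y\in\mathcal Y$ with image $t\in T$. For a finite $\cO_{T,t}$-module $V$, the $\cO_{\mathcal Y,y}$-module $\mathcal H(V)=H^1(\omega_{\mathcal X/T}^m\otimes V)$ is finite. The functor $\mathcal H$ is half exact by flatness, and $\mathcal H(k(t))=0$ by part (3) of the Main Theorem.

We show $\mathcal H(V)=0$ by induction on $\dim V$. It is enough to treat $V=\cO_{T,t}/\fp$ with $\fp$ a nonmaximal prime. For a nonunit $a\notin\fp$, the module $\mathcal H(V)/a\mathcal H(V)$ injects into $\mathcal H(V/aV)=0$. So $\mathcal H(V)=0$ by Nakayama's lemma.

Thus $V\mapsto H^0(\omega_{\mathcal X/T}^m\otimes V)$ is exact, which gives flatness and base change. Generation in degree one follows from the fibers, again by Nakayama's lemma.
\end{proof}

\section{Some examples}

\begin{ex}[A flip which is not $F$-pure]\label{ex:1}
Let $p=2$. Let $Z$ be the total space of $\cO_{\PP^2}(-1)^{\oplus2}$, with homogeneous coordinates $x_1,x_2,x_3$ of degree $1$ and $y_1,y_2$ of degree $-1$. Define $X\subset Z\times\mathbb A^2$ by
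\[
z^2=x_1y_1+x_2y_2,\qquad t^2=x_2y_1+x_1y_2z.
\]
Then $X$ is finite over $Z$, and $\omega_X$ is the pull-back of $\cO_{\PP^2}(-1)$. The morphism $f\colon X\to Y=\Spec H^0(\cO_X)$ contracts just the plane $y_1=y_2=z=t=0$.

We check that $X$ is terminal. The chart $x_2=1$ is smooth. On the chart $x_1=1$ put $v=z+x_2^2$ and $u=y_2+x_2v$. There $X$ is the product of a line and the terminal $3$-fold $uv=t^2+x_2^5$. The chart $x_3=1$ has the involution $x_1\leftrightarrow y_2$, $x_2\leftrightarrow y_1$. So only its origin $o$ remains.

The blow-up of $o$ has discrepancy $1$. Up to the involution it is covered by the $x_2$-chart, which is smooth, and the $x_1$-chart, which is the hypersurface
\[
t^2=x_2z^2+x_2^2y_2+x_1y_2z.
\]
This hypersurface is smooth where $t\ne0$, and $t$ times its equation contains the squarefree monomial $tx_1y_2z$. So it is strongly $F$-regular \cite{G}, hence canonical, being Gorenstein \cite{HaW}. Thus $o$ is terminal, and $f$ is a flipping contraction from a Gorenstein terminal $4$-fold with nonisolated singularities.

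The product of the two equations of $X$ lies in $\m_o^{[2]}$. By Fedder's criterion \cite{F}, $X$ is not $F$-pure at $o$. A Frobenius splitting of $Y$ would extend to $X$, since $f$ is small. So $Y$ is not $F$-pure either.
\end{ex}

\begin{ex}[$\Xi$ cannot be a curve]\label{ex:2}
Assume that $\operatorname{char}k\ne2$ and that $k$ is not algebraic over a finite field. On an elliptic curve $B$, choose line bundles $M_1,M_2$ of degree $3$ such that $M_1\otimes M_2^{-1}$ is not torsion. Put $Z=\Spec_B\Sym(M_1^{\oplus3})$, so that $\omega_Z$ is the pull-back of $M_1^3$. Let $\mathcal L$ be the pull-back of $M_1^{-3}\otimes M_2^{-1}$.

The sections of $\mathcal L^2$ of degree $9$ in the fiber coordinates form the space $\Sym^9k^3\otimes H^0(M_1^3\otimes M_2^{-2})$. This is a very ample system on $\PP^2\times B$. Let $X\to Z$ be the double cover defined by a general such section. Then $X$ has hypersurface singularities, is smooth outside the curve over the zero section, and $\omega_X$ is the pull-back of $M_2^{-1}$. Contracting that curve gives a flipping contraction $X\to Y=\Spec H^0(\cO_X)$.

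The part of $\bigoplus_{m\ge0}H^0(X,M_2^{-m})$ fixed by the covering involution is
\[
\bigoplus_{a,m\ge0}\Sym^ak^3\otimes H^0(B,M_1^a\otimes M_2^{-m}).
\]
Its nonzero bidegrees are $(0,0)$ and the pairs with $a>m$. This semigroup is not finitely generated. Hence the canonical algebra is not finitely generated, and the flip does not exist.
\end{ex}

\end{document}
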